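\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\pt}{\partial}
\newcommand{\bp}{\overline{\partial}}
\newcommand{\og}{\omega}
\newcommand{\sqt}{\sqrt{-1}}
\newcommand{\vps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mo}{\mathcal{O}}
\newcommand{\mee}{\mathcal{E}}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\mg}{\mathcal{G}}
\newcommand{\ml}{\mathcal{L}}
\newcommand{\mcc}{\mathcal{C}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Plurisubharmonic functions on semistable bundles]{Plurisubharmonic functions on semistable bundles over compact complex manifolds and the Pereira--Touzet conjecture}
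\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all plurisubharmonic functions of logarithmic growth on a semistable sheaf of degree zero over an arbitrary compact Gauduchon manifold. They correspond to the functions on one fibre which are invariant under a holonomy group. From this we deduce the conjecture of Pereira and Touzet, on every compact K\"ahler manifold: a foliation whose tangent sheaf is stable of degree zero is Hermitian flat or has algebraic leaves.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a connected compact complex manifold of dimension $n$, and fix a Gauduchon metric $\og$ on it, so that $\pt\bp\og^{n-1}=0$. The degree of a coherent sheaf $\mee$ is
\[
\deg\mee=\int_X c_1(\det\mee,h)\wedge\frac{\og^{n-1}}{(n-1)!},
\]
where $h$ is any metric on $\det\mee$. A reflexive sheaf of degree zero is semistable (resp.\ stable) if all nonzero subsheaves of smaller rank have degree $\le 0$ (resp.\ $<0$). A semistable $\mee$ has a Jordan--H\"older filtration. We write $\Gr(\mee)$ for the direct sum of the double duals of its stable quotients. By the Donaldson--Uhlenbeck--Yau theorem and its extensions (\cite{UY,LY,BS,Pan}), $\Gr(\mee)$ carries a Hermitian-Einstein connection away from its singularities.

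When $\mee$ is locally free and $\og$ is also astheno-K\"ahler, Nie and Zhang (\cite{NZ}) proved that the Hermitian-Yang-Mills flow on $\mee$ subconverges, and Chen, Li, Zhang and Zhang (\cite{CLZZ}) identified the limit with $\Gr(\mee)$. A main use of this theory is to study positivity. Li, Nie and Zhang (\cite{LNZ}) applied the flow to extend to such manifolds the structure theorem of Demailly, Peternell and Schneider (\cite{DPS}) for numerically flat bundles. Cao, Deng and Matsumura (\cite{CDM}) have now proved that theorem on all compact complex manifolds.

Much less is known about weaker forms of positivity. Recall that the dual $E^*$ of a bundle $E$ is \emph{pseudo-effective} if the total space of $E$ carries a plurisubharmonic (psh) function $u\not\equiv-\infty$ with $u(tv)=u(v)+\log|t|$. On projective varieties, Druel (\cite{Dr}), H\"oring and Peternell (\cite{HP}), and Campana, Cao and P\u aun (\cite{CCP}) showed that a non-flat stable sheaf of degree zero is not pseudo-effective, under assumptions on its rank or on the stability of its symmetric powers; see also \cite{La}. Some such assumption is needed, as the function $\log|\det|$ on an endomorphism bundle shows.

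In this paper we find all these functions, for every semistable sheaf of degree zero, with no condition on $(X,\og)$. Let $X^\circ$ be the set where $\mee$ and its Jordan--H\"older quotients are locally free. Put $E=\mee|_{X^\circ}$, fix $x_0\in X^\circ$ and put $V=E_{x_0}$. Let $G\subset GL(V)$ be the Tannakian group of $E$ (see Section \ref{s:hol}) and $U$ its unipotent radical. The group $G/U$ contains the closure $K$ of the holonomy group of the Hermitian-Einstein connection on $\Gr(\mee)$. Let $\fh$ be the holonomy algebra of this connection and $N\subset G/U$ the connected subgroup with Lie algebra $\fh_\C$. We set
\[
H=\text{the preimage of $KN$ in $G$}.
\]
Thus $K$ and $N$ are read off from $\Gr(\mee)$, while $U$ records the extensions which are lost in the limit of the flow. Let $\ml(E)$ be the set of psh functions $u\not\equiv-\infty$ on the total space of $E$ such that, for some constant $A$, the function $u-A\log(1+|v|)$ is bounded above over each compact subset of $X^\circ$. Define $\ml(V)$ in the same way.

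\begin{thm}\label{main}
Let $(X,\og)$ be a compact Gauduchon manifold and $\mee$ a semistable reflexive sheaf of degree zero. Then restriction to the fibre $V$ is a bijection from $\ml(E)$ onto the set of $H$-invariant functions in $\ml(V)$.

In particular, if $\mee$ is locally free, then $\mee^*$ is pseudo-effective if and only if $V$ carries an $H$-invariant psh function $u\not\equiv-\infty$ with $u(tv)=u(v)+\log|t|$.
\end{thm}

For example, there is no such function if $H\supset SL(V)$ and $\dim V\ge2$, in agreement with \cite{HP}. For the non-split extension of $\mo$ by $\mo$ on an elliptic curve, $H=\C$ and the function is unique up to a constant, which is \cite[Example 1.7]{DPS}.

Our second result concerns foliations, that is, saturated subsheaves $\mf\subset T_X$ closed under the Lie bracket. We say that $\mf$ has \emph{algebraic leaves} if the leaf through a general point lies in a compact analytic set of the same dimension. Foliations with positive slopes have algebraic leaves, by Bost (\cite{Bo}), Bogomolov and McQuillan (\cite{BM}) and Campana and P\u aun (\cite{CP}) on projective manifolds, and by Ou (\cite{Ou}) on K\"ahler manifolds. In slope zero, linear foliations on tori show that flat sheaves must be excluded. Pereira and Touzet (\cite{PT}) conjectured that a foliation on a projective manifold has algebraic leaves if its tangent sheaf is stable with $c_1=0$ and $c_2\neq0$. This was confirmed in \cite{Dr,HP,CCP} under the additional assumptions mentioned above, and these cases are a key step in the singular Beauville--Bogomolov decomposition. To our knowledge the general case has remained open.

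\begin{thm}\label{fol}
Let $X$ be a compact K\"ahler manifold and $\mf$ a foliation on $X$ which is semistable of degree zero with respect to some Gauduchon metric.
\begin{enumerate}[(1)]
\item There are saturated subsheaves $\mf'\subset\mg\subset\mf$ such that $\mg$ is a foliation with algebraic leaves, $\deg\mf'=0$, and $\Gr(\mf/\mf')$ is a Hermitian flat vector bundle (possibly zero).
\item If $\mf$ is stable, then it has algebraic leaves or it is a Hermitian flat vector bundle. In particular the Pereira--Touzet conjecture holds.
\end{enumerate}
\end{thm}

For polystable sheaves, Theorem \ref{main} is proved by a Bochner argument. The unipotent radical is treated by a rigidity argument based on Berndtsson's theorem on Bergman kernels (\cite{Be}). The Tannakian construction follows the ideas of Nori (\cite{No}) and of Balaji and Koll\'ar (\cite{BK}).

The difficulty in Theorem \ref{fol} is that $\mf^*$ may be pseudo-effective, and then the known algebraicity criteria do not apply. We use instead the bundles of jets along the leaves. Even for stable $\mf$ these are in general only semistable. Their Tannakian groups single out a family of formal arcs in the leaves, and we show that the Zariski closure of this family is still tangent to $\mf$. This step follows the method of Bost, and the use of mass concentration to replace sections on a K\"ahler manifold is taken from \cite{Ou,CaP}.

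Section 2 constructs the group $H$ and proves the estimates we need. Theorem \ref{main} is proved in Section 3 and Theorem \ref{fol} in Section 4.

\section{The holonomy group and some basic estimates}

Fix an analytic set $Z\subset X$ of codimension at least $2$, and put $X^\circ=X\setminus Z$ and $\Delta=\sqt\Lambda_\og\pt\bp$. We call a holomorphic vector bundle $E$ on $X^\circ$ \emph{extendable} if it is the restriction of a reflexive sheaf $\mee$ on $X$. The extension is unique and morphisms extend to it. Degree and stability always refer to the extension.

A saturated coherent subsheaf of $E$ extends to one of $\mee$. Indeed, locally on $X$ it is given by a meromorphic map to a Grassmannian, and such a map extends across $Z$ by Levi's theorem. So subbundles, quotients, duals and tensor products of extendable bundles are extendable.

\subsection{Hermitian-Einstein metrics}

A \emph{generic frame} of $E$ over a ball $B\subset X$ consists of sections $e_1,\dots,e_r$ of $\mee$, where $r$ is the rank, and a holomorphic function $g\not\equiv0$ vanishing on $Z\cap B$, such that $g\mee\subset\bigoplus\mo e_i$. A smooth metric $h$ on $E$ is \emph{moderate} if its matrix in generic frames satisfies
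\[
\log^+|h|+\log^+|h^{-1}|\in L^q_{loc}(B)\qquad\text{for all }q<\infty.
\]
The logarithm of the modulus of a nonzero holomorphic function lies in every $L^q_{loc}$. So this condition does not depend on the frame, and it is preserved by tensor operations.

\begin{lemma}\label{liou}
If $m\in L^3(X)$ and $\Delta m\ge0$ on $X^\circ$ in the sense of distributions, then $m$ is constant almost everywhere.
\end{lemma}

\begin{proof}
The $\vps$-neighbourhood of $Z$ has volume $O(\vps^4)$. Hence there are cut-off functions vanishing near $Z$ and tending to $1$ whose first and second derivatives tend to zero in $L^{3/2}$. It follows that $\Delta m\geq 0$ on $X$. This measure has total mass zero because $\og$ is Gauduchon. So $\Delta m=0$, and the maximum principle applies.
\end{proof}

The following existence theorem is known (\cite{BS,LY,Pan}). We recall the standard argument in order to record the growth of the metric.

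\begin{prop}\label{HE}
A stable extendable bundle $E$ of degree zero has a moderate metric $h$ with $\Lambda_\og F_h=0$.
\end{prop}

\begin{proof}
Take a composition of blow-ups $\hat X\to X$, biholomorphic over $X^\circ$, on which the pull-back of $\mee$ modulo torsion is locally free. Take a smooth metric on this bundle, and rescale it over $X^\circ$ so that its determinant is the Hermitian-Einstein metric of $\det\mee$. We obtain a moderate metric $h_0$ whose curvature extends smoothly to $\hat X$ and whose mean curvature $K_0=\sqt\Lambda_\og F_{h_0}$ is trace free. There is a quasi-psh function $\psi\le0$ on $X$, with logarithmic poles on the exceptional divisor, such that $C\og+\sqt\pt\bp\psi$ dominates a Hermitian metric of $\hat X$. Therefore
\[
|K_0|\le C'(C'+\Delta\psi),\qquad (1+|\psi|)|K_0|\in L^1(X).
\]

Exhaust $X^\circ$ by smooth domains $X_j$. By \cite{Zh} there are metrics $h_j=h_0e^{s_j}$ on $X_j$ with $\Lambda_\og F_{h_j}=0$ and $s_j=0$ on $\pt X_j$. Then $\tr s_j=0$. Extend $s_j$ by zero. The nonnegative function $\log(\tr e^{s_j}/r)$ has Laplacian $\ge-|K_0|$ on $X$. Adding $C'\psi$ and using the mean value inequality, we get
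\begin{equation}\label{c0}
|s_j|\le C(1+l_j+|\psi|),\qquad l_j=\|s_j\|_{L^1}.
\end{equation}
If $l_j$ has a bounded subsequence, the interior estimates (\cite{BS,ZZZ}) give a smooth limit $h$, and it is moderate by \eqref{c0}.

Suppose that $l_j\to\infty$. With $\Psi(a,b)=(e^{b-a}-1)/(b-a)$ we have the identity (\cite[\S2]{ZZZ})
\[
\int_{X_j}\tr(K_0s_j)+\int_{X_j}\langle\Psi(s_j)\bp s_j,\bp s_j\rangle=0.
\]
So a subsequence of $s_j/l_j$ converges weakly in $W^{1,2}_{loc}(X^\circ)$ and almost everywhere. By \eqref{c0} and dominated convergence, the limit is bounded and nonzero, and $\int\tr(K_0s_j/l_j)$ passes to the limit. Then \cite[Lemmas 5.4--5.7]{Si} give a weakly holomorphic projection $\pi\ne0,\mathrm{Id}$ with $\int\tr(\pi K_0)-|\bp\pi|^2\ge0$. By \cite{UY} it defines a saturated subsheaf over $X^\circ$, hence over $X$. The integral is a positive multiple of its degree, because the pull-back of $\og^{n-1}$ vanishes on exceptional divisors. This contradicts stability.
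\end{proof}

\begin{lemma}\label{boch}
Suppose that $E$ has a moderate metric with $\Lambda_\og F_h=0$. Then $E$ is a direct sum of stable bundles of degree zero, and its saturated subsheaves of degree zero are exactly the parallel subbundles.
\end{lemma}

\begin{proof}
Let $S$ be a saturated subsheaf of rank $k>0$ with $\deg S\ge0$. It defines a section $s$ of $\wedge^kE\otimes(\det S)^{-1}$. With a Hermitian-Einstein metric on $\det S$, we have
\[
\Delta\log(1+|s|^2)\ge\frac{|\nabla s|^2+c\,(\deg S)|s|^2}{(1+|s|^2)^2}
\]
for a constant $c>0$. By Lemma \ref{liou}, $\deg S=0$ and $\nabla s=0$, so $S$ is parallel. Applying this to $E$ and $E^*$ gives $\deg E=0$. A parallel subbundle and its orthogonal complement both have degree $\le0$, so both have degree zero. Finally, decompose $E$ into irreducible parallel subbundles.
\end{proof}

Applying the lemma to the graph of the identity, we see that the Chern connection of such a metric is unique.

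\subsection{The holonomy group}\label{s:hol}

Let $\mcc$ be the category of extendable bundles on $X^\circ$ which have a filtration by subbundles with stable quotients of degree zero. Every semistable reflexive sheaf of degree zero belongs to $\mcc$ for a suitable $Z$.

\begin{lemma}
The category $\mcc$ is closed under duals and tensor products. Its morphisms have constant rank, and their kernels and cokernels belong to $\mcc$.
\end{lemma}

\begin{proof}
The first assertion follows from Proposition \ref{HE} and Lemma \ref{boch}. A nonzero morphism between stable objects is generically invertible. Its determinant is a section of a line bundle of degree zero, so it has no zeros, and the morphism is an isomorphism.

Now let $S$ be stable and $S\to E$ nonzero. If $E_i$ is the first step of the filtration of $E$ containing the image, then $S\to E_i/E_{i-1}$ is an isomorphism. Thus $E_i=E_{i-1}\oplus S$, so $S$ is a subbundle and $E/S\in\mcc$. For a general morphism $E'\to E$, let $S$ be the first step of the filtration of $E'$. Apply induction to $E'/S\to E$ if the morphism vanishes on $S$, and to $E'/S\to E/S$ if it does not.
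\end{proof}

So $\mcc$ is a neutral Tannakian category, and each point of $X^\circ$ gives a fibre functor (\cite{DM}). Fix $E\in\mcc$ and put $V=E_{x_0}$. The tensor subcategory generated by $E$ is the category of representations of an algebraic group $G\subset GL(V)$. Let $P_x\subset\mathrm{Iso}(V,E_x)$ be the $G$-torsor of isomorphisms between the fibre functors at $x_0$ and at $x$.

By Chevalley's theorem, $G$ is the stabilizer of a line $\ell$ in a sum of tensor representations. If $\ell_x$ denotes the fibre of the corresponding line subbundle, then
\begin{equation}\label{chev}
P_x=\{p\in \mathrm{Iso}(V,E_x):\ p\,\ell=\ell_x\}.
\end{equation}
Hence $P\to X^\circ$ is a holomorphic principal $G$-bundle. The object corresponding to a representation $W$ is $P\times_GW$, and its space of sections is $W^G$. Taking $W\subset\C[G]$, we obtain the following.

\begin{lemma}\label{const}
Let $f$ be a holomorphic function on $P$. If the functions $g\mapsto f(pg)$, $p\in P$, all lie in one finite dimensional subspace of $\C[G]$, then $f$ is constant. In particular $P$ is connected. \qed
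\end{lemma}

Let $U$ be the unipotent radical of $G$ and $L=G/U$. Then $L$ and $P/U$ are the group and the principal bundle attached to $\Gr(E)$. Give $\Gr(E)$ the metric of Proposition \ref{HE}. By Lemma \ref{boch}, the subobjects of its tensor bundles are the parallel subbundles. So parallel transport preserves $P/U$, and the closure $K$ of the holonomy group is Zariski dense in $L$ by Chevalley's theorem. Since $K$ is compact, $L=K\exp(\sqt\,\fk)$, where $\fk$ is the Lie algebra of $K$. The closure $Q\subset P/U$ of the holonomy bundle is a principal $K$-bundle of unitary frames.

The holonomy algebra $\fh$ is normalized by $K$. So the connected Lie subgroup $N$ with Lie algebra $\fh_\C$ is normal in $L$. We do not need it to be closed. Let $H\subset G$ and $P_H\subset P$ be the preimages of $KN$ and $QN$. Each fibre of $P_H$ is an $H$-orbit, and the fibre at $x_0$ is $H$ itself. We choose a Levi subgroup and write $G=UL$, so that $H=UKN$.

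\begin{lemma}\label{sect}
Near every point of $X^\circ$, $P$ has a holomorphic section with values in $P_H$.
\end{lemma}

\begin{proof}
Let $q$ be a smooth section of the holonomy bundle over a ball $B$. The connection form of $q$ takes values in $\fh$. So the tangent spaces of the immersion $B\times N\to P/U$, $(x,a)\mapsto q(x)a$, are the sums of the horizontal spaces and $\fh_\C$. These spaces are complex, so the image is an immersed complex submanifold. Take a local holomorphic section of it and lift it to $P$.
\end{proof}

\subsection{Functions of logarithmic growth}

In a local holomorphic frame of $E$, a point $p\in P$ is a matrix. Let $|p|$ be the norm of the vector $(p,1/\det p)\in\C^M$, where $M=r^2+1$. For $A>0$, let $\ml_A(P)$ be the set of quasi-psh functions $u\not\equiv-\infty$ on $P$ such that $\sqt\pt\bp u\ge-A\og$ and $u-A\log(1+|p|)$ is bounded above locally over $X^\circ$. Let $\ml(P)$ be the set of psh functions which lie in some $\ml_A(P)$. No condition is imposed near $Z$, and the next lemma shows that none is needed.

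\begin{lemma}\label{growth}
There is a compact set $\Sigma\subset P$ with the following properties.
\begin{enumerate}[(1)]
\item $X$ is covered by finitely many balls with generic frames such that, if $\zeta(p)$ is the vector $(p,1/\det p)$ in the generic frame, then every $u\in\ml_A(P)$ satisfies
\[
u(p)\le\sup_\Sigma u+A\log(1+|\zeta(p)|)+CA\big(1+\big|\log|g(x)|\big|\big)
\]
for $p\in P_x$ with $g(x)\ne0$. The constant $C$ does not depend on $u$ or $A$.
\item The set $\{u\in\ml_A(P):\sup_\Sigma u=0\}$ is compact in $L^1_{loc}(P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $A=1$. Fix $z\in X$ and a generic frame over a ball $B$ centred at $z$. We shall shrink $B$ and replace $g$ by a multiple when necessary. By \eqref{chev}, over $B^*=B\setminus\{g=0\}$ the set $P$ is cut out by polynomials in $\zeta$ with coefficients in $\mo(B)$. So its closure $\overline P$ in $B\times\PP^M$ is analytic, of pure dimension $n+e$ with $e=\dim G$.

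The part of $\overline P$ at infinity has a fibre of dimension less than $e$. Choose a linear map $\lambda:\C^M\to\C^e$ such that $\PP(\ker\lambda)$ misses this fibre. The fibres which meet $\PP(\ker\lambda)$ lie over a proper analytic subset of $B$, and we may assume that $g$ vanishes there. By the Nullstellensatz, after replacing $g$ by a power,
\begin{equation}\label{noether}
|g(x)|\,(1+|\zeta|)\le C(1+|\lambda\zeta|)\qquad\text{on }P|_{B^*}.
\end{equation}
Thus $(x,\lambda\zeta):P|_{B^*}\to B^*\times\C^e$ is a finite branched covering. Let $\tilde u(x,w)$ be the maximum of $u$ on its fibre over $(x,w)$. For fixed $x$ this is a psh function of $w$ which grows at most like $\log|w|$. Hence
\begin{equation}\label{bern}
\tilde u(x,w)\le\max_{|w'|\le1}\tilde u(x,w')+\log^+|w|.
\end{equation}
For a fixed large constant $C_0$, the function
\[
m(x)=\max_{|w|\le1}\tilde u(x,w)+(r+1)\log|g(x)|+C_0|x|^2
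\]
is psh on $B^*$. Locally over $B\setminus Z$ we have
\begin{equation}\label{frames}
C^{-1}|g|(1+|\zeta|)\le 1+|p|\le C|g|^{-r}(1+|\zeta|).
\end{equation}
By \eqref{noether} and \eqref{frames}, $m$ is bounded above near each point of $B\setminus Z$. So it extends to a psh function on $B\setminus Z$, and then on $B$ because $Z$ has codimension at least $2$.

Choose a small linear disc centred at $z$ whose boundary avoids $\{g=0\}$. Apply the maximum principle on the nearby parallel discs. It bounds $m$ near $z$ by its supremum on a fixed compact subset of $B^*$, and hence by $\sup_{\Sigma_z}u+C$ for a fixed compact set $\Sigma_z\subset P$. Together with \eqref{bern} and the compactness of $X$, this proves (1).

For (2), let $\sigma$ be a local holomorphic section of $P$, and apply the mean value inequality to $x\mapsto u(\sigma(x)a)$ for $a\in G$. Since $\log|g|$ is integrable, (1) and \eqref{frames} give $u\le\log(1+|p|)+C$ locally over $X^\circ$, uniformly in $u$. As $P$ is connected, (2) follows from the usual compactness theorem for psh functions.
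\end{proof}

\section{Proof of Theorem \ref{main}}

We keep the notation of Section 2, and prove the following statement on the principal bundle.

\begin{thm}\label{princ}
Every $u\in\ml(P)$ is equal to a finite constant on $P_H$.
\end{thm}

\subsection{The reductive quotient}

\begin{prop}\label{red}
Theorem \ref{princ} holds for functions which are invariant under the right action of $U$.
\end{prop}

\begin{proof}
Such a function belongs to $\ml(P/U)$, so we may assume that $E=\Gr(E)$ and $G=L$. The fibre $Q_x$ is maximally totally real in $P_x$ and meets all its components. So $u$ is not identically $-\infty$ on $Q$, and it suffices to show that $u$ is constant on $QN$. Replacing $u$ by $\max(u+c,0)$ for arbitrary $c$, we may assume that $u\ge0$.

Given $x_1\in X^\circ$ and $q_1\in Q_{x_1}$, choose a local holomorphic section $\sigma$ of $P$ which passes through $q_1$ and is horizontal at $x_1$. Write $\sigma=q\,e^{\eta}$ with $q(x)\in Q$ and $\eta(x)\in\sqt\,\fk$. Then $e^{2\eta}$ is the matrix of the metric in the frame $\sigma$. Hence at $x_1$
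\begin{equation}\label{normal}
\eta=0,\qquad d\eta=0,\qquad 2\,\pt\bp\eta=-F,\qquad\Delta\eta=0,
\end{equation}
where $F$ is the curvature in the frame $q_1$.

\medskip\noindent\emph{Step 1. The function $u$ is constant almost everywhere on $Q$.}
Put $m(x)=\int_Ku(qk)^2\,dk$ for $q\in Q_x$. The metric is moderate, so $m\in L^3(X)$ by Lemma \ref{growth}(1). Over a ball in $X^\circ$, let $u_\vps$ be smooth psh functions decreasing to $u$ near $Q$, and define $m_\vps$ in the same way. We have $m_\vps(x)=\int_Ku_\vps(\sigma e^{-\eta}k)^2\,dk$. So \eqref{normal} gives, at $x_1$,
\[
\Delta m_\vps=\int_K\Delta\big(u_\vps(\sigma k)^2\big)\,dk\ge2\int_K|\pt^{\rm hor}u_\vps|^2(q_1k)\,dk,
\]
where $\pt^{\rm hor}$ is the horizontal part of $\pt$. Thus $\Delta m\ge0$, and $m$ is constant by Lemma \ref{liou}. Then $\Delta m_\vps\to0$ as distributions, so $\pt^{\rm hor}u_\vps\to0$ in $L^2_{loc}(Q)$. Therefore the horizontal derivatives of $u|_Q$ vanish as distributions.

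A right convolution of $u|_Q$ with a smooth function on $K$ has locally bounded vertical derivatives and zero horizontal derivatives. So it agrees almost everywhere with a locally Lipschitz function which is constant along horizontal curves. The holonomy bundle is dense in $Q$, so this function is constant. This proves Step 1.

\medskip\noindent\emph{Step 2. Invariance under $N$.}
Apply Step 1 to all right translates of $u$. We obtain a locally bounded function $\phi$ on $L$, invariant under $K$ on the left, such that for each $l$ we have $u(ql)=\phi(l)$ for almost all $q\in Q$. Now $u$ is the decreasing limit of the psh functions $\int u(p\exp\xi)\rho(\xi)\,d\xi$, where $\rho$ runs through radial mollifiers on the Lie algebra of $L$. So we may assume that $\phi$ is smooth. A psh function which agrees almost everywhere with a smooth function is equal to it. Hence $u(ql)=\phi(l)$ for all $q$ and $l$.

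The function $x\mapsto u(\sigma(x)l)=\phi(e^{\eta(x)}l)$ is psh. By \eqref{normal}, the value of its Levi form at $x_1$ on a vector $w$ is
\[
-\frac12\,\frac{d}{ds}\Big|_{s=0}\phi\big(e^{sF(w,\bar w)}\,l\big).
\]
This form is semipositive and has trace zero, so it vanishes. By the Ambrose--Singer theorem, the elements $F(w,\bar w)$ span $\sqt\,\fh$ as $q_1$ and $w$ vary. So $\phi$ is invariant on the left under $\sqt\,\fh$ as well as under $K$. It is therefore constant on $KN$.
\end{proof}

\subsection{The unipotent radical}

We use the following theorem of Berndtsson (\cite[Theorem 1.1]{Be}). Let $B$ be a ball and $\varphi$ a psh function on $B\times\C$. For $y\in B$ put
\[
\kappa(y,t)=\sup\Big\{|F(t)|^2:\ F\in\mo(\C),\ \int_\C|F|^2e^{-\varphi(y,\cdot)}\le1\Big\}.
\]
Then $\log\kappa$ is psh or identically $-\infty$. We also need two lemmas.

\begin{lemma}\label{holo}
Let $b$ be a complex valued function on a ball $B$, and let $c>0$. If $\log(c+|t+b(y)|^2)$ is psh on $B\times\C$, then $b$ is holomorphic.
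\end{lemma}

\begin{proof}
We may assume that $c=1$. For each $t$ the function $|t+b|^2$ is psh, and in particular $b$ is locally bounded. For $|a|=1$, the psh functions $(|Ra+b|^2-R^2)/2R$ converge locally uniformly to $\mathrm{Re}(\bar ab)$ as $R\to\infty$. Hence $b$ is pluriharmonic, and $b=b_1+\bar b_2$ with $b_1,b_2$ holomorphic. After the substitution $t\mapsto t-b_1$ we see that $\log(1+|t+\bar b_2|^2)$ is psh. But the complex Hessian of $\log(1+|t+\bar w|^2)$ in $(t,w)$ has determinant
\[
\frac{1-|t+\bar w|^4}{(1+|t+\bar w|^2)^4},
\]
which is negative for large $t$. So $db_2=0$.
\end{proof}

Call a function $f$ on $P_H$ \emph{holomorphic} if $f\circ\theta$ is holomorphic for every holomorphic map $\theta$ from a complex manifold to $P$ with values in $P_H$.

\begin{lemma}\label{PW}
Let $f$ be a Borel holomorphic function on $P_H$. Suppose that for some $A$ the function $(1+|p|)^{-A}|f|$ is bounded locally over $X^\circ$. Then $f$ is constant on some $U$-orbit.
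\end{lemma}

\begin{proof}
For $p\in P_H$ and $k\in K$, the function $a\mapsto f(pak)$ on $U$ is holomorphic and of polynomial growth. So it lies in a fixed finite dimensional space $W_0\subset\C[U]$. Let $\tau$ be an irreducible representation of $K$, with character $\chi_\tau$ and space of matrix coefficients $W_\tau\subset\C[L]$. Put
\[
f_\tau(p)=\int_Kf(pk)\chi_\tau(k^{-1})\,dk.
\]
This is again a holomorphic function on $P_H$.

Let $\sigma$ be a section as in Lemma \ref{sect}. There is a unique $R_x\in W_0\otimes W_\tau\subset\C[G]$ such that $f_\tau(\sigma(x)g)=R_x(g)$ for $g\in UK$, and it depends holomorphically on $x$. For $g\in UK$, the two holomorphic functions $f_\tau(\sigma(x)ga)$ and $R_x(ga)$ of $a\in N$ agree on $\exp\fh$, hence on $N$. So the equality holds for all $g\in H$.

Since $H$ is Zariski dense in $G$, the local functions $\sigma(x)g\mapsto R_x(g)$ glue to a holomorphic function on $P$ which extends $f_\tau$. The left translates of $W_0\otimes W_\tau$ span a finite dimensional space, so this function is constant by Lemma \ref{const}. By the Peter--Weyl theorem there is then a constant $c$ such that, for every $p\in P_H$, $f(pk)=c$ for almost all $k$. Fix $p$. By Fubini's theorem there is $k$ such that $f(pak)=c$ for almost all $a\in U$, hence for all $a\in U$. Finally $pUk=pkU$.
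\end{proof}

\begin{proof}[Proof of Theorem \ref{princ}]
Choose normal subgroups $U=U^{0}\supset U^{1}\supset\cdots\supset\{1\}$ of $U$ with one dimensional quotients. We show by induction on $j$ that every $U^j$-invariant function in $\ml(P)$ is $U$-invariant. Together with Proposition \ref{red}, this proves the theorem. Assume the statement for $j$, so that
\begin{equation}\label{ind}
\text{every $U^j$-invariant function in $\ml(P)$ is a finite constant on $P_H$.}
\end{equation}
Suppose that $u\in\ml(P)$ is invariant under $U^{j+1}$ but not under $U^j$. Replacing $u$ by $\max(u+c,0)$ with $c$ large, we may assume that $u\ge0$.

Write $U^j=\exp(\C\xi)U^{j+1}$ and put $u_p(t)=u(p\exp t\xi)$. This subharmonic function on $\C$ does not change when $p$ is multiplied by an element of $U^{j+1}$. Its growth rate
\[
s(p)=\lim_{R\to\infty}\frac{\max_{|t|=R}u_p}{\log R}
\]
is bounded independently of $p$, because $\exp t\xi$ is polynomial in $t$. It is positive whenever $u_p$ is not constant. So after multiplying $u$ by a constant we have $\sup_p s(p)=5$.

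\medskip\noindent\emph{Step 1. Bergman kernels.}
Let $\mathcal A_p$ be the space of entire functions in $L^2(e^{-u_p})$. Since $u_p\le5\log^+|t|+O(1)$, it consists of polynomials of degree at most one. If it contains a polynomial of degree one, then it contains the constants as well, since $e^{-u_p}\le1$. This happens when $s(p)>4$. Indeed, $u_p-s(p)\log|t|$ is subharmonic near $t=\infty$ with Lelong number zero. So $|t|^{s(p)}e^{-u_p}$ lies in every $L^q$ in the coordinate $1/t$, and H\"older's inequality gives $t\in\mathcal A_p$.

Let $\kappa(p)$ be the value at $t=0$ of the Bergman kernel of $\mathcal A_p$ on the diagonal. Its value at $t$ is then $\kappa(p\exp t\xi)$. The mean value inequality gives $\log\kappa(p)\le\max_{|t|\le1}u_p$. So $\log\kappa\in\ml(P)$ by Berndtsson's theorem.

The function $\kappa(p\exp t\xi)$ is a sum of squared moduli of affine functions of $t$. Let $\beta(p)$ be the coefficient of $|t|^2$. It is $U^j$-invariant and not identically zero. The mean of $R^{-2}\kappa(p\exp t\xi)$ over $|t|=R$ is $\beta(p)+R^{-2}\kappa(p)$. Its logarithm is psh and decreases to $\log\beta$ as $R\to\infty$. Hence $\log\beta\in\ml(P)$, and by \eqref{ind} $\beta$ is a positive constant on $P_H$. So $\dim\mathcal A_p=2$ for $p\in P_H$, and we can write
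\begin{equation}\label{kernel}
\kappa(p\exp t\xi)=\beta\,\big(c(p)+|t+f(p)|^2\big),\qquad p\in P_H,
\end{equation}
with $c(p)>0$. The function $f$ is Borel and satisfies
\begin{equation}\label{shift}
f(p\exp t\xi)=f(p)+t.
\end{equation}

\medskip\noindent\emph{Step 2. The function $f$ is holomorphic.}
Repeat the construction with $2\log\kappa$ in place of $u$. This weight has growth rate at most $4$, so only constants can be square integrable. The new Bergman kernel is therefore
\[
\kappa'(p)=\Big(\int_\C\kappa(p\exp t\xi)^{-2}\Big)^{-1},
\]
and on $P_H$ it equals $\beta^2c(p)/\pi$. As before $\log\kappa'\in\ml(P)$, and $\kappa'$ is $U^j$-invariant. By \eqref{ind}, $c$ is constant on $P_H$. Since $\log\kappa$ is psh, \eqref{kernel} and Lemma \ref{holo} now show that $f$ is holomorphic on $P_H$.

Moreover $|f|^2\le\kappa/\beta$, so Lemma \ref{PW} applies, and $f$ is constant on some $U$-orbit. This contradicts \eqref{shift}. So $u$ is $U^j$-invariant, and the induction is complete.
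\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
Let $u\in\ml(E)$ and $v\in V$. The function $p\mapsto u(pv)$ belongs to $\ml(P)$ or is identically $-\infty$. Since $P_H$ contains the identity of $V$, Theorem \ref{princ} gives
\begin{equation}\label{par}
u(pv)=u(v)\qquad\text{for all }p\in P_H,\ v\in V.
\end{equation}
So $u|_V$ is $H$-invariant, determines $u$, and is not identically $-\infty$. Conversely, an $H$-invariant function in $\ml(V)$ extends to $E$ by \eqref{par}. In the holomorphic trivializations given by Lemma \ref{sect} the extension does not depend on $x$, so it belongs to $\ml(E)$.

The correspondence preserves the condition $u(tv)=u(v)+\log|t|$, and this condition implies logarithmic growth. If $\mee$ is locally free, psh functions extend across the fibres over $Z$, which form a set of codimension at least $2$. This gives the last assertion. \qed

\section{Proof of Theorem \ref{fol}}

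Let $\og_0$ be a K\"ahler form on $X$, let $\pi_1,\pi_2$ be the projections of $X\times X$, and put $\Omega=\pi_1^*\og_0+\pi_2^*\og_0$ and $dd^c=\frac{\sqt}{\pi}\pt\bp$. Choose $Z$ so that over $X^\circ$ the sheaf $\mf$ is a subbundle of $T_X$ and belongs to $\mcc$. Put $V=\mf_{x_0}$ and $r=\dim V$.

\subsection{Formal arcs in the leaves}

For $k\ge1$, let $J^k$ be the bundle over $X^\circ$ whose fibre at $x$ is the algebra of $k$-jets at $x$ of functions on the leaf through $x$. It is a quotient of the bundle of $k$-jets of functions on $X$, so it is extendable. It has a filtration with quotients $S^i\mf^*$, $0\le i\le k$. Hence $J^k\in\mcc$.

Let $G_k$ and $P_k$ be the group and the principal bundle of $J^k$. We have surjections $G_{k+1}\to G_k$ and $P_{k+1}\to P_k$, with projective limits $G_\infty$ and $P_\infty$. Since $J^1=\mo\oplus\mf^*$, the group $G_1$ is the group of $\mf$. The multiplication of $J^k$ is a morphism in $\mcc$, so the points of $P_k$ are isomorphisms of algebras. In particular the kernel of $G_k\to G_1$ is unipotent. Thus $L$, $K$, $\fh$ and $N$ are the same for all $k$.

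Choose the Levi subgroups $L\subset G_k$ successively, so that they are compatible. By complete reducibility we can lift $V^*$ equivariantly and compatibly to the maximal ideals of the algebras $J^k_{x_0}$. This identifies $\varprojlim J^k_{x_0}$ with the ring $\hat\mo$ of formal functions on $(V,0)$, in such a way that $L$ acts linearly. A point $p\in P_\infty$ over $x$ now gives a formal parametrization $\hat p$ of the leaf through $x$ by $(V,0)$. An element $g\in G_\infty$ gives a formal automorphism $\hat g$ of $(V,0)$, and $\widehat{pg}=\hat p\circ\hat g$.

If $\fh=0$, Theorem \ref{fol}(1) holds with $\mf'=\mg=0$. Otherwise fix $\eta\in\fh_\C$ and $v\in V\setminus\{0\}$ with $\eta v=v$, and consider the formal arcs
\[
\gamma_p(t)=\big(x,\hat p(tv)\big)\quad\text{in }X\times X,\qquad p\in (P_\infty)_x.
\]
They satisfy
\begin{equation}\label{repar}
\gamma_{p\exp(s\eta)}(t)=\gamma_p(e^st),\qquad s\in\C.
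\end{equation}
If $f$ is a holomorphic function near a point of the diagonal, then the coefficient of $t^i$ in $f\circ\gamma_p$ is a holomorphic function on $P_k$, for any $k\ge i$, over an open subset of $X^\circ$. The next lemma shows that leading coefficients live on one fixed $P_k$.

\begin{lemma}\label{lead}
There are constants $k_0$ and $C_0$ with the following property. Let $f$ be holomorphic on $B\times B$, where $B\subset X^\circ$ is open, and suppose that $f\circ\gamma_p=a(p)t^i+O(t^{i+1})$ for all $p$ over $B$. Then $a$ is a function on $P_{k_0}$, and $(1+|p|)^{-C_0i}|a(p)|$ is bounded on $P_{k_0}$ locally over $B$.
\end{lemma}

\begin{proof}
For $F\in\hat\mo$, expand $F(\hat g(tv))$ in powers of $t$, with coefficients in the domain $\bigcup_k\C[G_k^0]$. Here $G_k^0$ is the identity component. If the series is nonzero, let $b_Ft^{i_F}$ be its leading term.

Suppose that $b_{F_0},\dots,b_{F_r}$ are algebraically independent. Consider the monomials $\prod F_\alpha^{n_\alpha}$ with $\sum n_\alpha i_{F_\alpha}<m$. Any nontrivial linear combination of them has a leading term of order less than $m$. So they are linearly independent modulo the $m$-th power of the maximal ideal of $\hat\mo$. Their number is at least $cm^{r+1}$ with $c>0$, while the quotient has dimension $O(m^r)$. This is a contradiction.

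Hence all the $b_F$ are algebraic over the function field of one group $G^0_{k_0}$. The kernels of $G_k\to G_{k_0}$ are connected, so all the $b_F$ are functions on $G^0_{k_0}$. On each component of each fibre, $a$ is zero or is one of the $b_F$. This proves the first assertion.

In a local trivialization, $a$ is a matrix coefficient of the action of $g^{-1}$ on $J^i_{x_0}$, and it depends holomorphically on $x$. We may assume that $i\ge1$. Write $g\in G_{k_0}$ as $l\exp\xi$, with $l\in L$ and $\xi$ in the Lie algebra of the unipotent radical. Then $l^{\pm1}$ and $\xi$ are bounded by a fixed power of $1+|g|$, up to a constant. Lift $\xi$ by a linear section to the level $\max(i,k_0)$. The element $l^{-1}$ acts on $J^i_{x_0}$ through symmetric powers of degree at most $i$.

The lift of $\xi$ acts on $J^i_{x_0}$ as a derivation with nilpotent linear part. Choose linear coordinates $z_1,\dots,z_r$ such that this linear part sends $z_\alpha$ into the span of the later coordinates, and give $z_\alpha$ the weight $r+\alpha-1$. Then the derivation raises weights, so its $2ri$-th power vanishes on $J^i_{x_0}$. Thus $\exp(-\xi)$ acts by a polynomial in $\xi$ of degree at most $2ri$. This proves the second assertion.
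\end{proof}

\subsection{The Zariski closure of the arcs}

Let $Y\subset X\times X$ be the smallest analytic set whose ideal vanishes on all the arcs $\gamma_p$. It contains the diagonal. For a coherent ideal $\fa\subset\mo_Y$, let $\ord\fa$ be the minimum over $p$ of the order of $\fa$ along $\gamma_p$. The condition that this order exceeds $i$ defines an analytic subset of the connected manifold $P_k$, for $k\geq i$. So the minimum is attained on a dense open set, and $\ord$ is additive on products. By the minimality of $Y$, it follows that $Y$ is irreducible and that $\ord\fa<\infty$ for $\fa\ne0$. Put $d=\dim Y$.

We call an irreducible analytic set $W\subset X\times X$ \emph{leafwise} if $\pi_1(W)=\pi_2(W)=X$ and
\begin{equation}\label{leafwise}
(d\pi_1|_W)^{-1}(\mf)=(d\pi_2|_W)^{-1}(\mf)
\end{equation}
on a nonempty open subset of $W$, and hence at its general point.

\begin{prop}\label{key}
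The set $Y$ is leafwise.
\end{prop}

By Hironaka's theorem there is a resolution $\mu:\tilde Y\to Y$ which is the blow-up of a coherent ideal $\mathcal J\subset\mo_Y$. The K\"ahler assumption is used only in the next lemma, which rests on Demailly's mass concentration method (\cite[\S6]{De2}).

\begin{lemma}\label{mass}
Let $q\in\tilde Y$ and $0\neq g\in\fm_q\subset\mo_{\tilde Y,q}$. There is $c>0$ such that for every $m\ge1$ one can find positive integers $j,\nu$ with $m\nu/j\ge c\,m^{1/d}$, and a nonzero coherent ideal $\fa\subset\mo_Y$, with the following properties.
\begin{enumerate}[(1)]
\item The ideal $\fa\mo_{\tilde Y,q}$ is integral over $((g)+\fm_q^m)^\nu$.
\item The blow-up $Y'$ of $\fa$ is smooth, and the line bundle $\fa\mo_{Y'}$ has a smooth metric whose Chern form is $\ge-j\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\mathcal J\mo_{\tilde Y}=\mo(-D_0)$. For a small rational $\delta>0$, the class $[\mu^*\Omega]-\delta D_0$ contains a K\"ahler form $\tilde\og$. Choose coordinates at $q$ in which $g(z_1,0,\dots,0)$ has finite order $e$, and put
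\[
\rho=\tfrac12\log\big(|g|^2+|z_2|^{2m}+\dots+|z_d|^{2m}\big).
\]
If $\rho_\vps$ is a regularized maximum of $\rho$ and $\log\vps$, then $(dd^c\rho_\vps)^d$ is smooth, is supported near $q$, and has mass $em^{d-1}$. Choose a rational number $c_m\ge2c\,m^{-(d-1)/d}$ with $c_m^d\,em^{d-1}<\int(\tilde\og/2)^d$. This is possible with $c>0$ independent of $m$.

By Yau's theorem there are smooth $\frac12\tilde\og$-psh functions $\varphi_\vps$ with $\sup\varphi_\vps=0$ and
\[
(\tfrac12\tilde\og+dd^c\varphi_\vps)^d\ge c_m^d(dd^c\rho_\vps)^d.
\]
The comparison principle on a fixed ball around $q$ gives $\varphi_\vps\le c_m\rho_\vps+C$, with $C$ independent of $\vps$. A limit $\varphi$ is a $\frac12\tilde\og$-psh function with $\varphi\le c_m\rho+C$ near $q$.

By Demailly's regularization theorem (\cite{De1}), for large $k$ there is a $\frac34\tilde\og$-psh function $\varphi_k$ which differs by a locally bounded function from $\frac1{2k}\log\sum|s_\alpha|^2$. Here the $s_\alpha$ are local generators of the ideal $\mathcal I$ of germs $s$ with $|s|^2e^{-2k\varphi}$ integrable. By Skoda's division theorem,
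\[
\mathcal I_q\subset(g,z_2^m,\dots,z_d^m)^{\lfloor kc_m\rfloor-d}.
\]
So for large $k$ we have $\varphi_k\le\frac12c_m\rho+O(1)$ near $q$.

Let $Y'\to\tilde Y$ be a composition of blow-ups with smooth centres such that $\mathcal I\mo_{Y'}=\mo(-D_1)$. We omit pull-backs from the notation. There is an effective $\mathbb Q$-divisor $D_2$ such that $\frac14[\tilde\og]-D_2$ is a K\"ahler class on $Y'$. The class $\frac34[\tilde\og]-\frac1kD_1$ contains a positive current with bounded potentials, so it is nef. Hence $[\Omega]-D$ is a K\"ahler class, where $D=\delta D_0+\frac1kD_1+D_2$.

In particular $-D$ is ample relative to $Y$. Take $j$ large and divisible, and let $\fa$ be the direct image of $\mo(-jD)$ on $Y$. It is contained in $\mu_*\mo(-j\delta D_0)=\mathcal J^{j\delta}$, so it is an ideal of $\mo_Y$. Since $\mo(-jD)$ is relatively very ample, $Y'$ is the blow-up of $\fa$ and $\fa\mo_{Y'}=\mo(-jD)$. This gives (2).

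A local section $f$ of $\fa$ satisfies $|f\circ\mu|\le Ce^{j\varphi_k}\le C'e^{\nu\rho}$ near $q$, where $\nu=jc_m/2$. This is the analytic criterion for integral dependence, and (1) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Suppose that $Y$ is not leafwise. We construct a function in $\ml(P_{k_0})$ which violates Theorem \ref{princ}.

\medskip\noindent\emph{Step 1. A valuation on $\tilde Y$.}
Choose $p_0\in P_\infty$ at which $\mathcal J$ has order $\ord\mathcal J$, and let $x_1$ be its base point. Take generators $e_0,e_1,\dots$ of $\mathcal J$ near $(x_1,x_1)$ such that $e_0$ attains this order. The quotients $(e_\alpha\circ\gamma_p)/(e_0\circ\gamma_p)$ are power series in $t$ whose coefficients are holomorphic near $p_0$. They define lifts $\tilde\gamma_p$ of the arcs to $\tilde Y$. Put $q=\tilde\gamma_{p_0}(0)$.

For $F\in\mo_{\tilde Y,q}$ write $F\circ\tilde\gamma_p=\sum b_i(p)t^i$, where each $b_i$ is a holomorphic germ at the image of $p_0$ in some $P_k$. Set
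\[
w(F)=\min_i\,\big(i+\text{order of vanishing of $b_i$ at $p_0$}\big).
\]
This is a valuation with values in $\mathbb N\cup\{\infty\}$, and $w\ge1$ on $\fm_q$.

Let $\chi_1,\dots,\chi_{n-r}$ be local first integrals which define $\mf$ near $x_1$. The functions $\chi_\alpha\circ\pi_1-\chi_\alpha\circ\pi_2$ vanish on the arcs. If their pull-backs to $\tilde Y$ all vanished identically near $q$, then \eqref{leafwise} would hold on an open subset of $Y$. So one of them defines a germ $0\ne g\in\fm_q$ with $w(g)=\infty$.

\medskip\noindent\emph{Step 2. Quasi-psh functions on $P_{k_0}$.}
For each $m$ take $j,\nu,\fa$ as in Lemma \ref{mass}, and put $i=\ord\fa$ and $\tau_m=i/j$. Let $f=(f_0,\dots,f_s)$ be local generators of $\fa$, extended to $X\times X$, and let $a(p)\in\C^{s+1}$ be the coefficient of $t^i$ in $f\circ\gamma_p$. By Lemma \ref{lead}, $a$ is defined on $P_{k_0}$. It vanishes only on a nowhere dense analytic subset.

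Locally $Y'$ is the closure of the graph of $[f]$ in $Y\times\PP^s$, and $\fa\mo_{Y'}=\mo(1)$. Substitute $\gamma_p$ in the homogeneous equations of $Y'$ and take the terms of lowest order. We see that $((x,x),[a(p)])\in Y'$ whenever $a(p)\ne0$. So $a(p)$ is a point of the dual of the line bundle $\fa\mo_{Y'}$, and this point does not depend on the generators. Using the dual of the metric in Lemma \ref{mass}(2), we define
\[
u_m=\frac1j\log\|a\|\qquad\text{on }P_{k_0}.
\]
Locally over $X^\circ$ we have $u_m=\frac1j\log|a|+O(1)$. This function has the following properties.
\begin{enumerate}[(a)]
\item $dd^cu_m\ge-2\og_0$. This holds where $a\neq0$, since $\Omega$ restricts to $2\og_0$ on the diagonal, and therefore everywhere.
\item $u_m\in\ml_A(P_{k_0})$ with $A=C(1+\tau_m)$ and $C$ independent of $m$. This follows from (a) and Lemma \ref{lead}.
\item $u_m(p\exp s\eta)=u_m(p)+\tau_m\,\mathrm{Re}\,s$. This follows from \eqref{repar}.
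\item The Lelong number of $u_m$ at the image of $p_0$ is at least $c\,m^{1/d}-\tau_m$. Indeed, $w(f_\alpha\circ\mu)\ge m\nu$ by Lemma \ref{mass}(1) and Step 1. So $a$ vanishes at $p_0$ to order at least $m\nu-i$.
\end{enumerate}

\medskip\noindent\emph{Step 3. Passing to the limit.}
By (b) and Lemma \ref{growth}(2), the functions $(u_m-\sup_\Sigma u_m)/(1+\tau_m)$ lie in a compact subset of $\ml_C(P_{k_0})$. So their Lelong numbers at a fixed point are bounded, and (d) gives $\tau_m\to\infty$. Let $u$ be the limit of a subsequence. By (a) it is psh, so $u\in\ml(P_{k_0})$. By (c),
\[
u(p\exp s\eta)=u(p)+\mathrm{Re}\,s.
\]
But $\exp s\eta\in N\subset H$, and by Theorem \ref{princ} $u$ is a finite constant on $(P_{k_0})_H$. This is a contradiction.
\end{proof}

\subsection{The algebraic part of the foliation}

For $W\subset X\times X$ write $W_x=\{y:(x,y)\in W\}$. The next lemma is a form of the standard construction of the algebraic part of a foliation.

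\begin{lemma}\label{alg}
There is a foliation $\mg\subset\mf$ with algebraic leaves such that, for every leafwise set $W'$, we have $T_yW'_x\subset\mg_y$ at the general point $(x,y)$ of $W'$.
\end{lemma}

\begin{proof}
The diagonal is leafwise. Let $W$ be a leafwise set of maximal dimension, and let $W'$ be any leafwise set. Call a point of $W$ or $W'$ \emph{good} if near it the set is smooth, lies in $X^\circ\times X^\circ$, is submersive over both factors, and satisfies \eqref{leafwise}. Let $(x,y)\in W$ and $(x',y)\in W'$ be good. The analytic set
\[
R=\{(a,b,c,e)\in X^4:\ (a,b)\in W,\ (c,b)\in W',\ (c,e)\in W'\}
\]
is smooth at $(x,y,x',y)$. Let $W''$ be the image under $(a,e)$ of the irreducible component through this point. It is analytic by Remmert's theorem. Near this point $a$ and $e$ are submersions, and the four conditions $da\in\mf$, $db\in\mf$, $dc\in\mf$, $de\in\mf$ on a tangent vector of $R$ are equivalent. So $W''$ is leafwise, and $\dim W''\le\dim W$.

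On the other hand, at our point $de(\ker da)$ contains $T_yW_x+T_yW'_{x'}$. Comparing dimensions, we obtain
\[
T_yW'_{x'}\subset T_yW_x.
\]
Taking $W'=W$, we see that $T_yW_x$ does not depend on $x$. So the meromorphic map $(x,y)\mapsto T_yW_x$ on $W$ descends to a meromorphic section of a Grassmann bundle of $T_X$. It defines a saturated subsheaf $\mg$, and $\mg\subset\mf$ by \eqref{leafwise}. Through a general point $y$ there passes an integral manifold of $\mg$ which is open in the compact analytic set $W_x$. So $\mg$ is a foliation with algebraic leaves, and it has the required property.
\end{proof}

\noindent{\bf Proof of Theorem \ref{fol}.}
(1) Let $\mg$ be as in Lemma \ref{alg}, and let $\eta$, $v$ and $Y$ be as above. By Proposition \ref{key}, the fibres $Y_x$ are tangent to $\mg$ outside a proper analytic subset of $Y$. For general $x$ no component of $Y_x$ lies in this subset, and $\mg$ is regular at $x$. So the germ of $Y_x$ at $x$ lies in the leaf of $\mg$ through $x$. This germ contains the formal arcs $\hat p(tv)$. Taking their tangent vectors, we get
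\begin{equation}\label{tangent}
pv\in\mg_x\qquad\text{for general $x$ and all }p\in(P_1)_x.
\end{equation}

The elements of $\fh$ act diagonalizably on $V$. So the subspace spanned by $\fh V$ has a basis of vectors $v$, each satisfying $\eta v=v$ for some $\eta\in\fh_\C$. Let $V'\subset V$ be the $G_1$-submodule generated by this subspace, and let $\mf'\subset\mf$ be the corresponding saturated subsheaf, which has degree zero. By \eqref{tangent}, $\mf'\subset\mg$.

Since $\fh$ acts trivially on $V/V'$, the Hermitian-Einstein connection of $\Gr(\mf/\mf')$ is flat on $X^\circ$. The fundamental groups of $X^\circ$ and $X$ agree, so this flat bundle extends to a Hermitian flat bundle on $X$. By reflexivity the extension is $\Gr(\mf/\mf')$.

(2) If $\mf$ is stable, then $\mf'=\mf$ or $\mf'=0$. In the first case $\mf=\mg$ has algebraic leaves. In the second case $\mf$ is Hermitian flat, so its real Chern classes vanish. \qed

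\end{document}
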